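\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{algorithm,algpseudocode}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\cube}[1]{\{\pm1\}^{#1}}
\newcommand{\bx}{\bm{x}}
\newcommand{\bs}{\bm{s}}
\newcommand{\bv}{\bm{v}}
\newcommand{\brho}{\bm{\rho}}
\newcommand{\bsigma}{\bm{\sigma}}
\newcommand{\bphi}{\bm{\phi}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\PTF}{\mathrm{PTF}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
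\DeclareMathOperator{\poly}{poly}

\title{Randomized Subspace Testing of Polynomial Threshold Functions with Dimension-Free Query Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how to test, from function values alone, whether a Boolean function of $n$ variables is the sign of a polynomial of degree at most $d$ or is $\epsilon$-far from every such function.
For each fixed $d$, we give a tester under the uniform distribution whose query complexity is polynomial in $1/\epsilon$ and independent of $n$.
To our knowledge, a bound independent of $n$ was previously available only for halfspaces ($d=1$).
The tester restricts the function to one random low-dimensional subspace and tries to fit a polynomial model there; it is non-adaptive and has one-sided error.
We also show that the same method works under the Gaussian distribution, with $(2d/\epsilon)^{O(d^2)}$ queries.
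\end{abstract}

\section{Introduction}

This paper concerns \emph{polynomial threshold functions} (PTFs), the functions $f=\sign(q)$ where $q$ is a real polynomial of degree at most $d$ in $n$ variables.
They are a basic class in learning theory and circuit complexity \cite[Chapter 5]{ODonnell2014}, and for $d=1$ they are the halfspaces, or weighted voting rules.
We are interested in the associated property testing problem \cite{Goldreich1998} when $n$ is large: given black-box access to $f$, decide with few evaluations whether $f$ is a PTF of degree at most $d$, or disagrees with every such PTF on at least an $\epsilon$ fraction of the inputs.

The direct approach is to fit a polynomial in all $n$ variables, which takes $\tilde O(n^d/\epsilon)$ queries by the general reduction from testing to proper learning \cite{Goldreich1998}.
For halfspaces, Matulef, O'Donnell, Rubinfeld and Servedio \cite{Matulef2010} removed the dependence on $n$, giving two-sided testers with $\poly(1/\epsilon)$ queries under both the uniform and the Gaussian distribution.
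Their starting point is that a halfspace with no influential variable can be recognized from its mean and its Fourier weight at level one.
This has no direct analogue for $d\geq2$.
For example, a majority and a product of two disjoint majorities are both balanced quadratic PTFs with no influential variable, but their Fourier weights up to level two tend to $2/\pi$ and $4/\pi^2$.

Halfspace testing has since been studied with random samples in place of queries \cite{Balcan2012,Harms2019}, with relative error \cite{Chen2026}, and under unknown distributions, where $\tilde\Omega(n)$ queries are necessary \cite{Chen2022}.
In Gaussian space, there are dimension-free tolerant testers for functions of boundedly many linear forms with bounded surface area \cite{De2021}, but a quadratic PTF need not be close to such a function.
For PTFs of higher degree, lower bounds are known for distribution-free testing from samples \cite{Blais2021}.

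Our approach comes from derivative-free optimization, where building a quadratic model in all $n$ variables is similarly expensive.
Cartis and Roberts \cite{Cartis2023,Cartis2024} instead build the model from function values in a random low-dimensional subspace.
In \cite{Cartis2024}, following \cite{Shao2021}, they show that such a model detects a full-space obstruction, namely negative curvature, when the subspace is \emph{well-aligned}: the offending direction keeps its length and stays nearly orthogonal to the directions that could mask it.
We apply this principle with functions in the role of directions.

\subsection{Contributions}
As far as we know, it has been open since \cite{Matulef2010} whether PTFs of any degree $d\geq2$ can be tested with a number of queries independent of $n$, under either distribution.
We answer this for every $d$, with two results.
\begin{itemize}
\item On the Boolean cube, PTFs of degree at most $d$ can be tested with $(2/\epsilon)^{C(d)}$ queries, where $C(d)$ depends only on $d$ (Theorem~\ref{thm_cube}).
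The tester draws one random subspace and solves one linear program.
It is non-adaptive and never rejects a PTF, which appears to be new even for $d=1$.
The polynomial dependence on $\epsilon$ rests on a structural result (Lemma~\ref{lem_junta}): at most points, the order of magnitude of a low-degree polynomial is determined by one fixed set of polynomially many variables.
\item Under the Gaussian distribution, the same algorithm with a Gaussian subspace uses $(2d/\epsilon)^{O(d^2)}$ queries, and is again non-adaptive and one-sided (Theorem~\ref{thm_gauss}).
\end{itemize}
Several other ingredients have precedents.
Hashing variables into buckets is standard in testing juntas and classes close to juntas \cite{Fischer2004,Diakonikolas2007}.
Restriction to random subspaces is standard for algebraic properties over finite fields \cite{Alon2005,Kaufman2008}, where local views are combined by a vote, as in \cite{Blum1993}.
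Here a local view gives only the sign of a polynomial, so we combine views by a weighted average, with weights given by Forster's scaling \cite{Forster2002}.
Robust versions of Chow's theorem \cite{De2014,Diakonikolas2019} are the usual way to pass from low-degree information to closeness of signs.
We avoid them because their bounds are not polynomial in $\epsilon$.

\paragraph*{Structure}
Section~\ref{sec_background} defines the problem and states the published results that we use.
Section~\ref{sec_cube} gives the algorithm and its analysis on the cube.
Section~\ref{sec_gauss} treats Gaussian space, where the argument is much shorter.

\paragraph*{Notation}
Points of $\cube{n}$ are drawn uniformly, and $\langle u,v\rangle:=\E[uv]$ and $\|u\|:=\E[u^2]^{1/2}$.
The Fourier expansion is $u=\sum_{S\subseteq[n]}u[S]\chi_S$, where $\chi_S(\bx):=\prod_{i\in S}x_i$.
We write $u^{=k}$, $u^{\leq k}$, $u^{>k}$ and $u^{\geq k}$ for its parts of the indicated degrees, and $\Inf_i(u):=\sum_{S\ni i}u[S]^2$.
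For $I\subseteq[n]$, the function $u_{I,\bx}$ is obtained by fixing the variables in $I$ to the values $\bx_I$, so that $\|u_{I,\bx}\|^2=\E[u^2\mid\bx_I]$.
Averaging over these variables gives $\E_Iu:=\sum_{S\cap I=\emptyset}u[S]\chi_S$.
We set $t_-:=\max(-t,0)$.
Finally, $\poly_d(1/\epsilon)$ denotes a quantity bounded by $(2/\epsilon)^C$ with $C$ depending only on $d$, and $\tilde O$ and $\tilde\Omega$ suppress logarithms.

\section{Background} \label{sec_background}

On a cube of any dimension, let $\PTF_d$ be the class of functions $\sign(q)$, where $q$ has degree at most $d$ and no zero on the cube.
Excluding zeros loses nothing, since adding a small constant removes them and changes no other sign.
Throughout, $d\geq1$ and $\epsilon\in(0,1)$.
For $f:\cube{n}\to\{\pm1\}$, let $\dist(f,\PTF_d):=\min_{g\in\PTF_d}\Pr[f\neq g]$.

\begin{definition} \label{def_tester}
An \emph{$\epsilon$-tester} for $\PTF_d$ is a randomized algorithm that queries $f$, accepts with probability at least $2/3$ if $f\in\PTF_d$, and rejects with probability at least $2/3$ if $\dist(f,\PTF_d)\geq\epsilon$.
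It is \emph{one-sided} if it accepts every $f\in\PTF_d$ with probability one, and \emph{non-adaptive} if its queries do not depend on earlier answers.
\end{definition}

We use four known results.
The first is Bonami's inequality $\E[q^4]\leq9^d\|q\|^4$, combined with H\"older's inequality and with the Paley--Zygmund inequality respectively.

\begin{lemma}[Section 9.1, \cite{ODonnell2014}] \label{lem_hyper}
Let $q$ have degree at most $d$ on the cube, and set $c_0:=9^{-d}/4$.
Then $\E|q|\geq3^{-d}\|q\|$, and for every $\sigma$-field $\mathcal{F}$,
\begin{align}
\Pr\left[\E[q^2\mid\mathcal{F}]\geq\tfrac12\|q\|^2\right]\geq c_0. \label{eq_pz}
\end{align}
\end{lemma}

\begin{lemma}[Theorem 8, \cite{Carbery2001}; Theorem 2.1, \cite{Mossel2010}] \label{lem_cw}
There is an absolute constant $C_0\geq1$ such that the following holds for a standard Gaussian vector $\bm{g}$, a nonzero polynomial $q$ of degree at most $d$, and $\mu\in(0,1)$.
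\begin{enumerate}
\item[(a)] $\Pr\left[|q(\bm{g})|\leq\mu\,\E[q(\bm{g})^2]^{1/2}\right]\leq C_0d\mu^{1/d}$.
\item[(b)] If $q$ is multilinear and nonconstant, and $\Inf_i(q)\leq\mu\Var(q)$ for all $i$, then the distribution functions of $q(\bm{g})$ and of $q(\bx)$, $\bx\in\cube{n}$, differ by at most $C_0d\mu^{1/(8d)}$ everywhere.
\end{enumerate}
\end{lemma}

The third is the Fourier form of the bound $2^{O(d)}t^{1/(4d+6)}$ on the noise sensitivity of a PTF at noise rate $t$.

\begin{lemma}[\cite{Diakonikolas2010,Harsha2014}] \label{lem_tail}
There is an absolute constant $C_1$ such that $\|g^{>D}\|^2\leq2^{C_1d}D^{-1/(4d+6)}$ for all $g\in\PTF_d$ and all integers $D\geq1$.
\end{lemma}

The last is Chow's theorem in degree $d$ \cite[Section 5.1]{ODonnell2014}: a function in $\PTF_d$ is determined by its Fourier coefficients of degree at most $d$.
On $\cube{p}$ there are at most $(p+1)^d$ of these, each with at most $2^{p+1}$ possible values, which gives the following count.

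\begin{lemma} \label{lem_count}
On $\cube{p}$, the class $\PTF_d$ has at most $2^{(p+1)^{d+1}}$ members.
\end{lemma}

We also recall the condition that motivates our analysis.
In \cite{Cartis2024}, a Hessian of rank $r$ has eigenvectors $\bv_1,\ldots,\bv_r$, with $\bv_r$ the direction of most negative curvature.
A well-aligned $P\in\R^{n\times p}$ must satisfy, among other conditions,
\begin{align}
\|P^T\bv_r\|\geq1-\alpha \qquad\text{and}\qquad |(P^T\bv_i)^TP^T\bv_r|\leq2\alpha \quad\text{for } i<r. \label{eq_cr}
\end{align}
Each $\bv_i$ contributes an error, which is why that analysis needs low rank or low accuracy.
For us, $\bv_r$ will be a function with no low-degree part, and the $\bv_i$ will be the low-degree monomials.
There are about $n^d$ of them, but Lemma~\ref{lem_orth} below controls their combined effect independently of $n$.

\section{Testing on the Boolean Cube} \label{sec_cube}

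We need subspaces that map a small cube into the large one, so we use hashing matrices (see e.g.~\cite{Woodruff2014}).
Draw $h:[n]\to[p]$ and $\bsigma\in\cube{n}$ uniformly and independently, and define $P\in\R^{n\times p}$ by
\begin{align}
(P\bs)_i:=\sigma_is_{h(i)}, \qquad i\in[n]. \label{eq_hash}
\end{align}
As in \cite{Cartis2024}, a hat marks an object in the subspace.
In particular, $\hat u(\bs):=u(P\bs)$ for $\bs\in\cube{p}$.
The tester is Algorithm~\ref{alg_test}.

\begin{algorithm}[tbh]
\begin{algorithmic}[1]
\Statex \textbf{Inputs:} query access to $f$, degree $d$, subspace dimension $p$, number of queries $N$.
\State Draw a random matrix $P\in\R^{n\times p}$ according to \eqref{eq_hash}.
\State Draw $\bs_1,\ldots,\bs_N\in\cube{p}$ uniformly and independently, and query $f(P\bs_1),\ldots,f(P\bs_N)$.
\State By linear programming, look for a polynomial $\hat q$ of degree at most $d$ in $p$ variables with
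\begin{align}
f(P\bs_t)\,\hat q(\bs_t)\geq1, \qquad t=1,\ldots,N. \label{eq_lp}
\end{align}
\State \textit{Accept} if such a model exists, and \textit{reject} otherwise.
\end{algorithmic}
\caption{Random subspace tester for $\PTF_d$.}
\label{alg_test}
\end{algorithm}

If $f$ is a PTF then so is $\hat f$.
Our task is the converse: for suitable $p$ and $\gamma$, we show that the following assumption forces $\dist(f,\PTF_d)<\epsilon$.

\begin{assumption} \label{ass_local}
With probability at least $1/4$ over $P$, we have $\dist(\hat f,\PTF_d)\leq\gamma$.
\end{assumption}

The plan is to average the subspace models over all subspaces through a given point.
This average essentially has the sign of $f$, and it is close in norm to a polynomial of degree at most $d$.
On the cube this is not yet enough.
A polynomial such as $x_1+x_2+\lambda(x_3+\cdots+x_n)$, with $\lambda$ tiny, is far below its norm on half of the inputs, and there a small error can change the sign.
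We therefore show that $f$ has a small set $J$ of influential variables, and make the error small in \emph{relative} terms on the subcubes obtained by fixing $\bx_J$.
We then remove any remaining differences of scale by averaging over a few further variables.

\subsection{Well-Aligned Subspaces}

For $S\subseteq[n]$, let $h_*(S)$ be the set of $j\in[p]$ for which $|S\cap h^{-1}(j)|$ is odd.
Then
\begin{align}
\chi_S(P\bs)=\chi_S(\bsigma)\,\chi_{h_*(S)}(\bs). \label{eq_char}
\end{align}
Thus monomials restrict to monomials, and the only danger is a drop in degree.

\begin{lemma} \label{lem_collision}
Let $S,J\subseteq[n]$ be disjoint and let $0\leq k\leq|S|$.
Then
\begin{align}
\Pr\left[|h_*(S)\setminus h(J)|<k\right]\leq\frac{k(3k+|J|)}{p}.
\end{align}
\end{lemma}
\begin{proof}
Reveal $h$ on $J$ and on a set $S_0$ consisting of all but $k$ elements of $S$, and put $O:=h_*(S_0)\setminus h(J)$.
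Each remaining element changes the size of this set by at most one, so the event is impossible if $|O|\geq2k$.
Otherwise, reveal the remaining elements in turn.
Each lands in $O$, in $h(J)$, or in the bucket of an earlier one of them with probability at most $(3k+|J|)/p$.
If none does, the final size is $|O|+k\geq k$.
\end{proof}

\begin{definition} \label{def_aligned}
Given $J\subseteq[n]$, the map $h$ is \emph{well-aligned} with $S\subseteq[n]\setminus J$ if $|h_*(S)\setminus h(J)|\geq\min(|S|,d+1)$.
\end{definition}

By Lemma~\ref{lem_collision}, $h$ is well-aligned with any fixed $S$ with probability at least $1-\delta$, where
\begin{align}
\delta:=\frac{(d+1)(3d+3+|J|)}{p}. \label{eq_delta}
\end{align}
No union bound over $S$ will be needed.
The next lemma is our counterpart of \eqref{eq_cr}.

\begin{lemma} \label{lem_orth}
Every $u:\cube{n}\to\R$ satisfies $\E_P\|\hat u\|^2=\|u\|^2$.
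If also $u^{\leq k}=0$, then
\begin{align}
\E_P\|\hat u^{\leq k}\|^2\leq\frac{3(k+1)^2}{p}\|u\|^2.
\end{align}
\end{lemma}
\begin{proof}
By \eqref{eq_char}, $\hat u[T]=\sum_{S:h_*(S)=T}u[S]\chi_S(\bsigma)$, and so $\E_P\,\hat u[T]^2=\sum_Su[S]^2\,\Pr[h_*(S)=T]$.
Summing over all $T$ gives the first claim.
For the second, sum over $|T|\leq k$ and apply Lemma~\ref{lem_collision} with $J=\emptyset$ and with $k+1$ in place of $k$.
\end{proof}

As a first consequence, $f$ has few influential variables.

\begin{lemma} \label{lem_few}
Let $\tau\in(0,1)$, and use Lemma~\ref{lem_tail} to choose $D=\poly_d(1/\tau)$ with $\|g^{>D}\|\leq\tau/16$ for all $g\in\PTF_d$.
Suppose Assumption~\ref{ass_local} holds with
\begin{align}
\gamma\leq(\tau/32)^2 \qquad\text{and}\qquad p\geq192(D+2)^2/\tau^2. \label{eq_cond1}
\end{align}
Then at most $2D/\tau$ variables have $\Inf_i(f)>\tau$.
\end{lemma}
\begin{proof}
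Let $u:=f^{>D}$, $W:=\|u\|^2=\E[fu]$ and $v:=fu-W$.
Then $\|u\|,\|v\|\leq1$ and $v^{\leq0}=0$, and $\hat v^{\leq0}$ is the constant $\langle\hat f,\hat u\rangle-W$.
On the event in Assumption~\ref{ass_local}, we have $\|\hat f^{>D}\|\leq\tau/16+2\sqrt\gamma\leq\tau/8$, and hence
\begin{align}
W\leq\|\hat v^{\leq0}\|+\langle\hat f,\hat u\rangle\leq\|\hat v^{\leq0}\|+\|\hat u^{\leq D}\|+\frac{\tau}{8}\|\hat u\|.
\end{align}
Multiply by the indicator of that event and take $L^2$ norms over $P$.
Lemma~\ref{lem_orth} gives $W/2\leq(D+2)\sqrt{3/p}+\tau/8\leq\tau/4$.
So $\Inf_i(f)>\tau$ implies $\Inf_i(f^{\leq D})>\tau/2$, and the claim follows from $\sum_i\Inf_i(f^{\leq D})\leq D$.
\end{proof}

\subsection{From Subspace Models to a Full-Space Model}

We measure the accuracy of a full-space model separately on each subcube.

\begin{definition} \label{def_model}
A polynomial $Q$ of degree at most $d$ is a \emph{$(J,\xi)$-model} of $f$ if, with probability at least $1-\xi$ over $\bx$,
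\begin{align}
\|Q_{J,\bx}\|>0 \qquad\text{and}\qquad \E[(fQ)_-\mid\bx_J]\leq\xi\,\|Q_{J,\bx}\|. \label{eq_model}
\end{align}
\end{definition}

\begin{lemma} \label{lem_glue}
Let $J\subseteq[n]$, $\xi\in(0,1)$ and $R:=(|J|+1)^d$, and let $\delta$ be as in \eqref{eq_delta}.
Suppose Assumption~\ref{ass_local} holds with
\begin{align}
p\geq4|J|^2 \qquad\text{and}\qquad 32\cdot3^dR\,(\sqrt\delta+2\sqrt\gamma)\leq\xi^2. \label{eq_cond2}
\end{align}
Then $f$ has a $(J,\xi)$-model.
\end{lemma}
\begin{proof}
Let $\mathcal{A}$ be the set of $P$ for which $\dist(\hat f,\PTF_d)\leq\gamma$ and $h$ is injective on $J$.
Injectivity fails with probability at most $|J|^2/(2p)\leq1/8$, so $\Pr[\mathcal{A}]\geq1/8$.
For each $P\in\mathcal{A}$, fix a polynomial $\hat q_P$ of degree at most $d$, with no zero on $\cube{p}$, such that $\Pr_{\bs}[\hat f\hat q_P<0]\leq\gamma$.
Draw $P$ and $\bs$ independently and set $\bx:=P\bs$.
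Then $\bx$ is uniform and independent of $h$.
Moreover, $\bx_J$ is uniform conditionally on any $P\in\mathcal{A}$.

We first rescale the models so that no small set of them dominates on any subcube.
For $P\in\mathcal{A}$ and $\brho\in\cube{J}$, let
\begin{align}
\nu_P(\brho):=\E[\hat q_P(\bs)^2\mid P,\ \bx_J=\brho]^{1/2}>0.
\end{align}
This conditioning fixes $s_{h(i)}=\sigma_i\rho_i$ for $i\in J$ and leaves the other coordinates of $\bs$ uniform.
Each Fourier coefficient of the restricted model is a polynomial of degree at most $d$ in $\brho$.
So $\nu_P(\brho)^2$ is a positive semidefinite quadratic form in the vector $\bphi(\brho):=(\chi_S(\brho))_{S\subseteq J,\,|S|\leq d}$, which has some length $R_0\leq R$.
Adding a small multiple of the identity to this form gives a matrix $\Sigma_P\succ0$ with
\begin{align}
\nu_P(\brho)^2\leq\bphi(\brho)^T\Sigma_P\,\bphi(\brho)\leq2\nu_P(\brho)^2 \qquad\text{for all }\brho. \label{eq_sigma}
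\end{align}
The next step is a matrix form of Forster's scaling \cite{Forster2002}.
Let $X$ minimize $\E[\log\tr(X\Sigma_P)\mid\mathcal{A}]$ over $X\succ0$ with $\det X=1$.
A minimizer exists because the finitely many $\Sigma_P$ are positive definite, so the sublevel sets are compact.
Put $c_P:=\tr(X\Sigma_P)^{-1/2}$.
The Lagrange condition says that $\E[c_P^2\Sigma_P\mid\mathcal{A}]$ is a multiple of $X^{-1}$, and taking the trace against $X$ shows that it equals $X^{-1}/R_0$.
Also $c_P^2\Sigma_P\preceq X^{-1}$, since $c_P^2X^{1/2}\Sigma_PX^{1/2}$ is positive definite with trace one.
With $M(\brho):=(\bphi(\brho)^TX^{-1}\bphi(\brho))^{1/2}>0$, we obtain from \eqref{eq_sigma} that, for every $\brho$,
\begin{align}
c_P\nu_P(\brho)\leq M(\brho) \qquad\text{and}\qquad \E[c_P\nu_P(\brho)\mid\mathcal{A}]\geq\frac{\E[c_P^2\nu_P(\brho)^2\mid\mathcal{A}]}{M(\brho)}\geq\frac{M(\brho)}{2R}. \label{eq_balanced}
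\end{align}

We now average the rescaled models.
Let $Y:=c_P\hat q_P(\bs)$ if $P\in\mathcal{A}$ and $Y:=0$ otherwise, and define
\begin{align}
F(\bx):=\E[Y\mid\bx], \qquad A(\bx):=\E[\,|Y|\mid\bx], \qquad a(\brho):=\E[\,|Y|\mid\bx_J=\brho].
\end{align}
Conditioning on $\bx_J=\brho$ does not change the probability of any $P\in\mathcal{A}$.
Hence \eqref{eq_balanced}, together with Lemma~\ref{lem_hyper} applied to the restricted models, gives
\begin{align}
\E[Y^2\mid\bx_J=\brho]\leq M(\brho)^2 \qquad\text{and}\qquad a(\brho)\geq\frac{M(\brho)}{16\cdot3^dR}. \label{eq_moments}
\end{align}
We have $A-fF=2\,\E[\,|Y|\one\{f(\bx)Y<0\}\mid\bx]$ and $\Pr[f(\bx)Y<0]\leq\gamma$.
So, by Cauchy--Schwarz and \eqref{eq_moments},
\begin{align}
\E\left[\frac{|A-fF|}{M(\bx_J)}\right]\leq2\sqrt\gamma. \label{eq_sign_error}
\end{align}

Next we show that $F$ is close to a polynomial on every subcube.
Let $F_h(\bx):=\E[Y\mid h,\bx]$, so that $F=\E_hF_h$.
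By \eqref{eq_char},
\begin{align}
F_h[S]=\E_{\bsigma}\left[\one_{\mathcal{A}}\,c_P\,\chi_S(\bsigma)\,\hat q_P[h_*(S)]\right],
\end{align}
which vanishes unless $h$ is injective on $J$ and $|h_*(S)|\leq d$.
Let $Q_h$ be the sum of those terms $F_h[S]\chi_S$ for which $h$ is well-aligned with $S':=S\setminus J$.
For any nonzero term of $Q_h$,
\begin{align}
\min(|S'|,d+1)\leq|h_*(S')\setminus h(J)|=|h_*(S)\setminus h(J)|\leq d.
\end{align}
The minimum is therefore $|S'|$, so $h$ sends the elements of $S'$ to distinct buckets outside $h(J)$.
Thus $h$ is injective on $S$, and $|S|=|h_*(S)|\leq d$.
It follows that $Q:=\E_hQ_h$ has degree at most $d$.

Whether a term is kept in $Q_h$ depends on $S$ only through $S'$, so this selection commutes with fixing $\bx_J=\brho$.
That is, for each $S'\subseteq[n]\setminus J$,
\begin{align}
(F-Q)_{J,\brho}[S']=\E_h\left[\one\{h\text{ is not well-aligned with }S'\}\,(F_h)_{J,\brho}[S']\right].
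\end{align}
We apply Cauchy--Schwarz, sum over $S'$, and use Jensen's inequality and \eqref{eq_moments} to get
\begin{align}
\|(F-Q)_{J,\brho}\|^2\leq\delta\,\E_h\|(F_h)_{J,\brho}\|^2\leq\delta\,\E[Y^2\mid\bx_J=\brho]\leq\delta M(\brho)^2. \label{eq_degree_error}
\end{align}

Finally, let $e(\brho):=\E[\,|fQ-A|\mid\bx_J=\brho]/a(\brho)$.
From \eqref{eq_moments}, \eqref{eq_sign_error}, \eqref{eq_degree_error} and \eqref{eq_cond2},
\begin{align}
\E[e]\leq16\cdot3^dR\,(\sqrt\delta+2\sqrt\gamma)\leq\xi^2/2,
\end{align}
so $e\leq\xi/2$ with probability at least $1-\xi$.
On that event, $\|Q_{J,\bx}\|\geq\E[fQ\mid\bx_J]\geq(1-e)a\geq a/2>0$.
Since $A\geq0$, we also have $\E[(fQ)_-\mid\bx_J]\leq ea\leq\xi\|Q_{J,\bx}\|$, which is \eqref{eq_model}.
\end{proof}

\subsection{Anti-Concentration after Fixing Few Variables}

To turn a model into a nearby PTF, we must understand where a polynomial is much smaller than its norm.
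We first allow the variables to be fixed adaptively.

\begin{lemma} \label{lem_tree}
For $\theta\in(0,1)$ there are $m,1/\mu\leq\poly_d(1/\theta)$ with the following property.
For every $q$ of degree at most $d$ there is a decision tree such that, if $U(\bx)$ is the set of variables it reads on input $\bx$,
\begin{align}
\Pr\left[|U(\bx)|\leq m\ \text{ and }\ |q(\bx)|\geq\mu\,\|q_{U(\bx),\bx}\|\right]\geq1-\theta.
\end{align}
\end{lemma}
\begin{proof}
This is a variant of the regularity lemmas in \cite{Diakonikolas2014,Harsha2014}, and we prove the form that we need.
Let $\mu:=(\theta/(8C_0d))^{8d}$, and call a polynomial $r$ of degree at most $d$ \emph{flat} if $\Inf_i(r)\leq\mu^2\|r\|^2$ for all $i$.
We claim that every flat $r$ satisfies
\begin{align}
\Pr[\,|r|<\mu\|r\|\,]\leq\theta/2. \label{eq_flat}
\end{align}
This is trivial for $r=0$.
If $r\neq0$ and $\Var(r)\leq\mu\|r\|^2$, then $|\E r|\geq\frac34\|r\|$, and Chebyshev's inequality bounds the probability by $4\mu$.
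Otherwise $\Inf_i(r)\leq\mu\Var(r)$ for all $i$, and Lemma~\ref{lem_cw} bounds it by $3C_0d\mu^{1/(8d)}$.
Both bounds are at most $\theta/2$.

The tree works in rounds.
If the current restriction $r$ of $q$ is flat at the start of a round, the tree stops.
Otherwise, it repeatedly reads a variable whose influence on the latest restriction exceeds $\mu^2\|r\|^2/2$, and the round ends when there is no such variable.
Reading a variable lowers the expected sum of all influences by exactly the influence of that variable.
This sum is nonnegative and starts at no more than $d\|r\|^2$, so a round reads at most $2d/\mu^2$ variables in expectation.
By \eqref{eq_pz}, with probability at least $c_0$ the round ends at a restriction with squared norm at least $\|r\|^2/2$, and such a restriction is flat.
Hence $\E|U(\bx)|\leq2d/(c_0\mu^2)$.
Take $m:=\lceil4d/(c_0\mu^2\theta)\rceil$, and combine Markov's inequality with \eqref{eq_flat} at each leaf.
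\end{proof}

The tree may read exponentially many different variables across its branches, which is too many for a polynomial bound.
The next lemma replaces all small sets of variables by a single one, simultaneously for a whole linear space of polynomials.

\begin{lemma} \label{lem_leverage}
Let $V$ be a linear space of polynomials of degree at most $d$, and let $m\geq1$ be an integer.
There is a set $I$ with $|I|\leq2dm^2\dim V$ such that
\begin{align}
\|\E_Iu\|\leq\sqrt2\,\|\E_Uu\| \qquad\text{for all } u\in V \text{ and all } U\subseteq[n] \text{ with } |U|\leq m.
\end{align}
\end{lemma}
\begin{proof}
We select variables by their leverage scores (see e.g.~\cite{Woodruff2014}).
Start from $L_0:=\emptyset$.
Given $L_t$, take an orthonormal basis $(v_b)$ of the space $\E_{L_t}V$, and set
\begin{align}
\lambda_t(i):=\sum_b\Inf_i(v_b), \qquad L_{t+1}:=L_t\cup\{i:\lambda_t(i)>1/(2m)\}.
\end{align}
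By Cauchy--Schwarz, $\Inf_i(v)\leq\lambda_t(i)\|v\|^2$ for all $v\in\E_{L_t}V$.
Since $\sum_i\lambda_t(i)\leq d\dim V$, each step adds at most $2dm\dim V$ variables, and so $I:=L_m$ has the stated size.

Fix $u$ and $U$.
The $m+1$ sets $L_{t+1}\setminus L_t$, $0\leq t\leq m$, are disjoint, so one of them misses $U$.
For this $t$ we have $\lambda_t(i)\leq1/(2m)$ for all $i\in U$, noting that $\lambda_t$ vanishes on $L_t$.
Thus $v:=\E_{L_t}u$ satisfies
\begin{align}
\|v\|^2\leq\|\E_Uv\|^2+\sum_{i\in U}\Inf_i(v)\leq\|\E_Uu\|^2+\tfrac12\|v\|^2.
\end{align}
As $L_t\subseteq I$, we conclude that $\|\E_Iu\|^2\leq\|v\|^2\leq2\|\E_Uu\|^2$.
\end{proof}

Applying this once for each degree gives the structural result.

\begin{lemma} \label{lem_junta}
For $\theta\in(0,1)$ there are $K\geq1$ and $\eta\in(0,1)$, with $K,1/\eta\leq\poly_d(1/\theta)$, such that the following holds.
For every $q$ of degree at most $d$ there is a set $I$ with $|I|\leq K$ and
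\begin{align}
\Pr\left[\,|q(\bx)|<\eta\,\|q_{L,\bx}\|\,\right]\leq\theta \qquad\text{for every fixed } L\supseteq I. \label{eq_junta}
\end{align}
\end{lemma}
\begin{proof}
Take $m$, $\mu$ and the tree from Lemma~\ref{lem_tree}, with $\theta/3$ in place of $\theta$.
We construct sets $\emptyset=I_{d+1}\subseteq I_d\subseteq\cdots\subseteq I_0=:I$.
Given $I_{k+1}$, let $V_k$ be the span of the polynomials $(q_{I_{k+1},\bx})^{=k}$ over all $\bx$.
These depend on $\bx$ only through the monomials of degree at most $d$ in $\bx_{I_{k+1}}$, and do so linearly, so $\dim V_k\leq(|I_{k+1}|+1)^d$.
Let $I_k'$ be the set given by Lemma~\ref{lem_leverage} for $V_k$, and put $I_k:=I_{k+1}\cup I_k'$.
Then $|I_k|+1\leq3dm^2(|I_{k+1}|+1)^d$, and hence
\begin{align}
\max(|I|,m)+1\leq K:=(3dm^2)^{(d+1)^d}.
\end{align}
If $w$ has degree at most $d$ and $|W|+1\leq K$, each coefficient of $w_{W,\bx}$ is a signed sum of at most $K^d$ coefficients of $w$, and no coefficient of $w$ is used twice.
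So, for every $\bx$,
\begin{align}
\|w_{W,\bx}\|\leq K^{d/2}\|w\|. \label{eq_crude}
\end{align}

Write $U:=U(\bx)$, $B:=\|q_{U,\bx}\|$ and $\Lambda:=(3(d+1)/\theta)^{1/2}$.
Conditionally on the leaf reached, $\|q_{U\cup I_{k+1},\bx}\|^2$ has mean $B^2$.
By Lemma~\ref{lem_tree} and Markov's inequality, with probability at least $1-2\theta/3$,
\begin{align}
|U|\leq m, \qquad |q(\bx)|\geq\mu B, \qquad \|q_{U\cup I_{k+1},\bx}\|\leq\Lambda B \quad\text{for } k=0,\ldots,d. \label{eq_good_x}
\end{align}
Fix such an $\bx$, and let $t_k:=\|(q_{I_k,\bx})^{\geq k}\|$, so that $t_{d+1}=0$ and $t_0=\|q_{I,\bx}\|$.
To bound $t_k$, write $r:=q_{I_{k+1},\bx}$, $u:=r^{=k}\in V_k$ and $w:=r^{>k}$, so that $\|w\|=t_{k+1}$.
When a set $W$ of variables is fixed, the monomials of $u$ that meet $W$ drop below degree $k$.
Therefore
\begin{align}
(r_{W,\bx})^{\geq k}=\E_Wu+(w_{W,\bx})^{\geq k}. \label{eq_split}
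\end{align}
With $W=U$, equations \eqref{eq_crude}--\eqref{eq_split} give $\|\E_Uu\|\leq\Lambda B+K^{d/2}t_{k+1}$.
With $W=I_k'$, equations \eqref{eq_crude} and \eqref{eq_split} and Lemma~\ref{lem_leverage} then give
\begin{align}
t_k\leq\sqrt2\,\|\E_Uu\|+K^{d/2}t_{k+1}\leq2\Lambda B+3K^{d/2}t_{k+1}.
\end{align}
Solving this recursion yields $\|q_{I,\bx}\|\leq\Lambda(3K^{d/2})^{d+1}B$, where $B\leq|q(\bx)|/\mu$.
Lastly, for $L\supseteq I$, Markov's inequality gives $\|q_{L,\bx}\|\leq\Lambda\|q_{I,\bx}\|$ except with probability at most $\Lambda^{-2}\leq\theta/3$.
So \eqref{eq_junta} holds with $\eta:=\mu\Lambda^{-2}(3K^{d/2})^{-(d+1)}$.
\end{proof}

\subsection{Query Complexity}

We can now round a model to a PTF.
The constants $K$ and $\eta$ in Lemma~\ref{lem_junta} do not depend on $L$, and this is what allows us to choose $\tau$ before $J$.

\begin{lemma} \label{lem_round}
There are $\xi,\tau\in(0,1)$ with $1/\xi,1/\tau\leq\poly_d(1/\epsilon)$ such that the following holds for every $J\subseteq[n]$.
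If $\Inf_i(f)\leq\tau$ for all $i\notin J$ and $f$ has a $(J,\xi)$-model, then $\dist(f,\PTF_d)<\epsilon$.
\end{lemma}
\begin{proof}
Take $K$ and $\eta$ from Lemma~\ref{lem_junta} with $\theta:=c_0\epsilon/8$, and set
\begin{align}
\xi:=c_0\eta\epsilon/64, \qquad \tau:=\xi^2/K.
\end{align}
Let $Q$ be the model, and let $I$ be the set given by Lemma~\ref{lem_junta} for $Q$.
Put $L:=I\cup J$ and $\bar Q:=\E_{I\setminus J}Q$, which has degree at most $d$.
Let $\bx'$ be obtained from $\bx$ by resampling the coordinates in $I\setminus J$.
Then
\begin{align}
f(\bx)\bar Q(\bx)=\E[f(\bx)Q(\bx')\mid\bx]\geq G(\bx)-2H(\bx), \label{eq_gh}
\end{align}
where
\begin{align}
G(\bx)&:=\E\left[\,|Q(\bx')|\mid\bx\right], \\
H(\bx)&:=\E\left[(fQ)_-(\bx')+|Q(\bx')|\,\one\{f(\bx)\neq f(\bx')\}\mid\bx\right].
\end{align}

We first bound $G$ from below.
For every $\bx$, applying \eqref{eq_pz} to $Q_{J,\bx}$ shows that $\|Q_{L,\bx'}\|\geq\frac12\|Q_{J,\bx}\|$ with conditional probability at least $c_0$.
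By \eqref{eq_junta} and Markov's inequality, for all $\bx$ outside a set of probability $2\theta/c_0=\epsilon/4$, the event $|Q(\bx')|<\eta\|Q_{L,\bx'}\|$ has conditional probability at most $c_0/2$.
For these $\bx$,
\begin{align}
G(\bx)\geq\frac{c_0\eta}{4}\|Q_{J,\bx}\|. \label{eq_g}
\end{align}

To bound $H$, let $\mathcal{G}$ be the event \eqref{eq_model}, which depends only on $\bx_J=\bx'_J$.
We have $\Pr[f(\bx)\neq f(\bx')]\leq\sum_{i\in I\setminus J}\Inf_i(f)\leq K\tau$ and $\E[Q(\bx')^2\mid\bx_J]=\|Q_{J,\bx}\|^2$.
So, by \eqref{eq_model} and Cauchy--Schwarz,
\begin{align}
\E\left[\one_{\mathcal{G}}\,\frac{H(\bx)}{\|Q_{J,\bx}\|}\right]\leq\xi+\sqrt{K\tau}=2\xi.
\end{align}
Hence the probability that $\mathcal{G}$ holds and $H(\bx)\geq c_0\eta\|Q_{J,\bx}\|/8$ is at most $16\xi/(c_0\eta)=\epsilon/4$.
Together with \eqref{eq_gh} and \eqref{eq_g}, this gives $\Pr[f\bar Q\leq0]\leq\xi+\epsilon/4+\epsilon/4<\epsilon$.
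Adding a small constant to $\bar Q$ to remove its zeros completes the proof.
\end{proof}

Our main result follows by combining Lemmas~\ref{lem_few}, \ref{lem_glue} and \ref{lem_round}.

\begin{theorem} \label{thm_cube}
For every $d\geq1$ and $\epsilon\in(0,1)$ there are $p,1/\gamma\leq\poly_d(1/\epsilon)$, independent of $n$, such that every $f:\cube{n}\to\{\pm1\}$ with $\dist(f,\PTF_d)\geq\epsilon$ satisfies
\begin{align}
\Pr_P\left[\dist(\hat f,\PTF_d)>\gamma\right]>3/4. \label{eq_main}
\end{align}
With this $p$ and with
\begin{align}
N:=\left\lceil\frac{(p+1)^{d+1}+3}{\gamma}\right\rceil, \label{eq_N}
\end{align}
Algorithm~\ref{alg_test} is a non-adaptive, one-sided $\epsilon$-tester for $\PTF_d$ that makes $\poly_d(1/\epsilon)$ queries.
\end{theorem}
\begin{proof}
Take $\xi$ and $\tau$ from Lemma~\ref{lem_round}, and then $D$ from Lemma~\ref{lem_few}.
Choose $p$ and $\gamma$ so that \eqref{eq_cond1} holds, and so that \eqref{eq_cond2} holds whenever $|J|\leq2D/\tau$.
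This is possible with $p,1/\gamma\leq\poly_d(1/\epsilon)$.

If \eqref{eq_main} fails, then Assumption~\ref{ass_local} holds.
By Lemma~\ref{lem_few}, the set $J:=\{i:\Inf_i(f)>\tau\}$ has at most $2D/\tau$ elements.
By Lemma~\ref{lem_glue}, $f$ has a $(J,\xi)$-model, and so $\dist(f,\PTF_d)<\epsilon$ by Lemma~\ref{lem_round}.
This contradiction proves \eqref{eq_main}.

The queries of Algorithm~\ref{alg_test} do not depend on $f$.
If $f=\sign(q)\in\PTF_d$, then a large multiple of $\bs\mapsto q(P\bs)$ satisfies \eqref{eq_lp}, so the algorithm always accepts.
Conversely, if it accepts, then some member of $\PTF_d$ agrees with $\hat f$ at $\bs_1,\ldots,\bs_N$.
When $\dist(\hat f,\PTF_d)>\gamma$, Lemma~\ref{lem_count} bounds the probability of this by $2^{(p+1)^{d+1}}e^{-\gamma N}\leq e^{-3}$.
So if $\dist(f,\PTF_d)\geq\epsilon$, the algorithm rejects with probability at least $\frac34(1-e^{-3})>2/3$.
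\end{proof}

\paragraph*{Summary of complexity}
The dependence on $d$ is dominated by Lemma~\ref{lem_junta}.
With $\theta=c_0\epsilon/8$ we have $\log m=O(d^2\log(2/\epsilon))$ and $\log K=O((d+1)^d\log m)$.
Each later choice of parameter multiplies the logarithm by at most a polynomial in $d$.
The number of queries is therefore at most $(2/\epsilon)^{C(d)}$ with $C(d)=(d+1)^{d+O(1)}$.
Forming a query takes $O(n)$ operations, and the linear program \eqref{eq_lp} can be solved in $\poly_d(1/\epsilon)$ time.

\begin{remark}
Because the error is one-sided, Theorem~\ref{thm_cube} also provides short certificates.
If $\dist(f,\PTF_d)\geq\epsilon$, then there are $\poly_d(1/\epsilon)$ inputs on which no member of $\PTF_d$ agrees with $f$, however large $n$ is.
\end{remark}

\section{Testing in Gaussian Space} \label{sec_gauss}

Now let $f:\R^n\to\{\pm1\}$ be measurable, and take norms and distances on $\R^n$ under $N(0,I)$.
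Here $\PTF_d$ consists of the functions equal almost everywhere to $\sign(q)$, for a nonzero polynomial $q$ of degree at most $d$.
The notation $u^{=k}$ and $u^{\leq k}$ refers to the Hermite expansion.

We run Algorithm~\ref{alg_test} with one change: $P$ has independent $N(0,1/p)$ entries, as in \cite{Cartis2024}.
Then $P\bs\sim N(0,I)$ for each $\bs\in\cube{p}$.
The restriction $\hat u(\bs)=u(P\bs)$ is still a function on $\cube{p}$, so Assumption~\ref{ass_local} keeps its meaning.
The orthogonality estimate also carries over.

\begin{lemma} \label{lem_orth_gauss}
If $u$ is square integrable and $u^{\leq d}=0$, then $\E_P\|\hat u^{\leq d}\|^2\leq\delta_0\|u\|^2$, where $\delta_0:=3(d+1)^2/p$.
\end{lemma}
\begin{proof}
For $\bs,\bs'\in\cube{p}$, the standard Gaussian vectors $P\bs$ and $P\bs'$ have correlation $\bs^T\bs'/p$.
Hence (see \cite[Section 11.2]{ODonnell2014})
\begin{align}
\E_P[\hat u(\bs)\hat u(\bs')]=\sum_{k>d}\|u^{=k}\|^2(\bs^T\bs'/p)^k.
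\end{align}
For a uniformly random $h:[k]\to[p]$, we have $(\bs^T\bs'/p)^k=\E_h[\chi_{h_*([k])}(\bs)\chi_{h_*([k])}(\bs')]$.
Therefore $\E_P\,\hat u[T]^2=\sum_{k>d}\|u^{=k}\|^2\,\Pr[h_*([k])=T]$.
Sum over $|T|\leq d$ and apply Lemma~\ref{lem_collision} with $J=\emptyset$.
\end{proof}

Every polynomial is anti-concentrated in Gaussian space, so we no longer need to fix any variables.

\begin{theorem} \label{thm_gauss}
For every $d\geq1$ and $\epsilon\in(0,1)$ there are $p,1/\gamma\leq(2d/\epsilon)^{O(d)}$ such that Algorithm~\ref{alg_test}, with Gaussian $P$ and with $N$ given by \eqref{eq_N}, is a non-adaptive, one-sided $\epsilon$-tester for $\PTF_d$ under $N(0,I)$.
It makes $(2d/\epsilon)^{O(d^2)}$ queries.
\end{theorem}
\begin{proof}
Let $\mu:=(\epsilon/(2C_0d))^d$ and $\xi:=3^{-d}\mu\epsilon/32$, and choose $p$ and $\gamma$ with $\sqrt{\delta_0}+2\sqrt\gamma\leq\xi$.
We show that Assumption~\ref{ass_local} implies $\dist(f,\PTF_d)<\epsilon$.

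On the event in that assumption, choose $\hat q_P$ of degree at most $d$ with $\|\hat q_P\|=1$ and $\Pr_{\bs}[\hat f\hat q_P<0]\leq\gamma$.
We make this choice depend only on $\hat f$, so that it is measurable, and we set $\hat q_P:=0$ off the event.
As in Lemma~\ref{lem_glue}, let $\bx:=P\bs$, $Y:=\hat q_P(\bs)$, $F:=\E[Y\mid\bx]$ and $A:=\E[\,|Y|\mid\bx]$.
Then $\E|A-fF|\leq2\sqrt\gamma$ by Cauchy--Schwarz, and $\E A\geq3^{-d}/4$ by Lemma~\ref{lem_hyper}.
Put $Q:=F^{\leq d}$ and $u:=F-Q$.
Lemma~\ref{lem_orth_gauss} gives
\begin{align}
\|u\|^2=\E[Yu(\bx)]=\E_P\langle\hat q_P,\hat u^{\leq d}\rangle\leq\sqrt{\delta_0}\,\|u\|.
\end{align}
Thus $\E|fQ-A|\leq\xi$, which implies $\E(fQ)_-\leq\xi$ and $\|Q\|\geq\E A-\xi\geq3^{-d}/8$.
By Lemma~\ref{lem_cw}(a) and Markov's inequality,
\begin{align}
\Pr[fQ\leq0]\leq\Pr\left[|Q|\leq\mu\|Q\|\right]+\Pr\left[(fQ)_->\mu\|Q\|\right]\leq\frac{\epsilon}{2}+\frac{8\cdot3^d\xi}{\mu}<\epsilon.
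\end{align}
So \eqref{eq_main} holds whenever $\dist(f,\PTF_d)\geq\epsilon$, and the rejection probability is bounded as in Theorem~\ref{thm_cube}.
If instead $f=\sign(q)$ almost everywhere, then almost surely $f(P\bs)q(P\bs)>0$ for all $\bs\in\cube{p}$, and the algorithm accepts.
\end{proof}

Table~\ref{tab_compare} compares our bounds with the earlier ones.

\begin{table}[tbh]
\centering
\begin{tabular}{lcccc}
\hline
Method & Degree & Distribution & Queries & Error \\ \hline
Full space (learning) & any $d$ & any & $\tilde O(n^d/\epsilon)$ & one-sided \\
Matulef et al.~\cite{Matulef2010} & $d=1$ & uniform, Gaussian & $\poly(1/\epsilon)$ & two-sided \\
Subspace (Theorem~\ref{thm_cube}) & any $d$ & uniform & $(2/\epsilon)^{C(d)}$ & one-sided \\
Subspace (Theorem~\ref{thm_gauss}) & any $d$ & Gaussian & $(2d/\epsilon)^{O(d^2)}$ & one-sided \\ \hline
\end{tabular}
\caption{Query complexity of testing $\PTF_d$ in $n$ variables, where $C(d)=(d+1)^{d+O(1)}$.}
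\label{tab_compare}
\end{table}

\begin{remark}
The exponents in our bounds are large, and we do not claim that they are optimal.
Our testers are also only weakly tolerant.
Each query has the underlying distribution, so a function within distance $1/(3N)$ of a PTF is accepted with probability at least $2/3$, but we do not estimate $\dist(f,\PTF_d)$ to a prescribed additive error.
Some assumption on the distribution is unavoidable, by the lower bound in \cite{Chen2022}.
\end{remark}

\section{Conclusion}

We have shown that polynomial threshold functions of any fixed degree can be tested with $\poly(1/\epsilon)$ non-adaptive queries and one-sided error, on the Boolean cube and in Gaussian space, where fitting a model in the full space takes $\tilde O(n^d/\epsilon)$ queries.
The tester fits one model in one random subspace.
It works because restriction keeps high-degree functions nearly orthogonal to low-degree ones, so that suitably scaled subspace models average to a full-space model.

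Natural next questions are whether the exponent on the cube can be made polynomial in $d$, as it is in Gaussian space, and whether the distance from $\hat f$ to $\PTF_d$ approximates that of $f$ to within an additive $\epsilon$ for some $p$ independent of $n$.
The latter would give a fully tolerant tester.

\end{document}
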